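\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\epsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\lo}[1]{[\![#1]\!]}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fN}{\mathfrak N}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ex}{\mathrm{ex}}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[3D finite depth gravity-capillary waves]{Global regularity for the 3D
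finite depth gravity-capillary water waves with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global regularity and scattering for small localized solutions of the
$3D$ water waves system over a flat bottom, when gravity and surface tension both
act and the Bond number exceeds $1/3$. With unit depth and unit surface tension,
this is the range $0<g<3$. It extends the theorem of X.~Wang for $g=0$ to the
regime in which solitary waves of arbitrarily small energy exist.

The proof has three features.
\begin{itemize}
\item Every quadratic interaction is split into a normal form and a null form,
with bounds that remain uniform in the KP-I long wave limit.
\item The argument uses one spatial weight and no scaling vector field.
\item The energy estimate rests on the linearized system and on the exponential
locality of the Dirichlet-Neumann operator in finite depth.
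\end{itemize}
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The set-up of the problem and previous results}
Consider an ideal irrotational fluid in the region
$\{(x,y): x\in\R^2,\ -1<y<h(t,x)\}$, with surface tension $1$ and gravity $g$.
Let $\phi$ be the velocity potential. It is harmonic, satisfies $\p_y\phi=0$ on
the bottom, and has trace $\psi$ on the free surface. With
$G(h)\psi=(\p_y\phi-\nabla h\cdot\nabla\phi)|_{y=h}$, the equations are
\begin{equation}\label{ww}
\left\{\begin{aligned}
\p_th&=G(h)\psi,\\
\p_t\psi&=-gh+\dv\frac{\nabla h}{\sqrt{1+|\nabla h|^2}}-\frac12|\nabla\psi|^2
+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)}.
\end{aligned}\right.
\end{equation}
They conserve
$\mathcal H=\int\frac12\psi G(h)\psi+\frac g2h^2+\sqrt{1+|\nabla h|^2}-1\,dx$.
The Bond number is $1/g$. Put $G_0=|D|\tanh|D|$ and
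\[
u=(g+|D|^2)^{1/2}h+iG_0^{1/2}\psi,\qquad \Lambda(r)=\sqrt{(g+r^2)\,r\tanh r}.
\]
Then \eqref{ww} takes the form $(\p_t+i\Lambda)u=\cN$, where
$\Lambda=\Lambda(|D|)$ and $\cN$ is at least quadratic.

\smallskip\noindent$\bullet$\quad Previous results on local existence.
We use two facts. By Alazard-Burq-Zuily \cite{ABZ}, data in
$H^{\sigma+1/2}\times H^\sigma$ with $\sigma>3$ and $\inf(1+h)>0$ give a unique
local solution, continuous in time in that space. By de Poyferr\'e-Nguyen
\cite[Theorem 1.2 and its corollary]{dPN}, a solution with $H^\infty$ data
continues, and stays in $H^\infty$, as long as $(h,\nabla\psi)$ is bounded in
$W^{3,\infty}$ and $1+h$ is bounded away from zero.

\smallskip\noindent$\bullet$\quad Previous results on the long time behavior.
In infinite depth, small localized $3D$ solutions are global for gravity waves
\cite{GMS1,Wu}, capillary waves \cite{GMS2} and gravity-capillary waves
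\cite{DIPP}. For deep gravity waves, Ifrim-Pineau-Tataru \cite{IPT} recently
removed the localization. Over a flat bottom, Wang proved global regularity for
pure gravity waves \cite{W1} and for pure capillary waves \cite{W2}. The latter
is the closest earlier work. It treats \eqref{ww} with $g=0$, for data that are
small in a high Sobolev space and under two applications of the rotation and
dilation fields.

When both forces act in finite depth, large time existence is known in the long
wave regime \cite{MZZ}, but we know of no global result. For $0<g<3$ there are
fully localized solitary waves of arbitrarily small energy \cite{GS,BGSW}, and
\cite{W2} singles this out as the basic difference from $g=0$. For the KP-I
equation, which models these waves, small localized solutions nevertheless
scatter \cite{HIT}.

\subsection{Main difficulties in the presence of gravity}
Near zero frequency,
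\[
\Lambda(r)=\sqrt g\,r+\frac{3-g}{6\sqrt g}\,r^3+O(r^5).
\]
Long waves therefore travel at almost the same speed. Waves of frequencies
$\mu\le\lambda\ll1$ resonate at an angle of size $\lambda$. Even for parallel
frequencies the phase is only of size $\mu\lambda^2$, and the quadratic symbol
does not vanish on the resonant set. The linear decay rate $t^{-1}$ just fails to
be integrable, the system is quasilinear, and it has no scaling symmetry.

\subsection{Main result}
Let $\Omega=x^\perp\cdot\nabla$, and let $P_\nu$, $\nu\in2^{\mathbb Z}$, be radial
Littlewood-Paley projections.

\begin{theorem}\label{main}
There is an absolute integer $N$, divisible by $12$, with the following property.
Let $0<g<3$, $0<\delta\le1$ and $c_0=\sqrt g/12$. Assume that
\begin{equation}\label{data}
\sum_{b+|\alpha|\le 3N/2+1}
\Big(\|\jb x\Omega^b\p^\alpha(h_0,\nabla\psi_0)\|_{L^2}
+\|\Omega^b\p^\alpha\psi_0\|_{L^2}\Big)\le\ep_0,
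\end{equation}
where $\ep_0$ is small enough in terms of $g$ and $\delta$. Then \eqref{ww} has a
unique global solution $(h,\psi)\in C([0,\infty);H^{N+1/2}\times H^N)$ with data
$(h_0,\psi_0)$. It satisfies
\begin{equation}\label{m1}
\|u(t)\|_{H^N}+(1+t)^{-\delta}\big(\|u(t)\|_{H^{3N/2}}
+\|\Omega^Nu(t)\|_{L^2}\big)\ls\ep_0 .
\end{equation}
With $a_\nu=\min(\nu,1)^{1/100}\jb\nu^N$, for all $t\ge0$ and $T\ge1$,
\begin{equation}\label{m2}
\sum_\nu a_\nu\|P_\nu u(t)\|_{L^\infty(|x|\ge c_0t)}\ls\frac{\ep_0}{1+t},\qquad
\sum_\nu a_\nu\Big(\frac1T\int_T^{2T}\|P_\nu u\|_{L^\infty(\R^2)}^2dt\Big)^{1/2}
\ls\frac{\ep_0}T .
\end{equation}
Moreover, there is $u_+\in H^N$ such that
\begin{equation}\label{m3}
\|u(t)-e^{-it\Lambda}u_+\|_{H^N}\ls\ep_0(1+t)^{-0.55}.
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{m2}, no nontrivial traveling wave satisfies \eqref{data}. Because of the
waves of \cite{GS,BGSW}, smallness of the energy alone cannot give scattering.
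\end{remark}

\begin{remark}
Together with \cite{W2}, the theorem gives small data global regularity for all
$0\le g<3$. We do not reprove the case $g=0$. Compared with \cite{W2}, we use one
power of $|x|$ instead of two, but more rotations. In the region $|x|<c_0t$ we
obtain the rate $t^{-1}$ only in the mean.

The range $g\ge3$ remains open. At $g=3$ the cubic term in the expansion of
$\Lambda$ vanishes. For $g>3$, $\Lambda$ has an inflection point and parallel
waves can resonate.
\end{remark}

\subsection{Main ideas of the proof}
For $g<3$ the function $\Lambda$ is strictly convex, so parallel frequencies do
not resonate. We use this to write
\[
1=p\,\Phi+q\,\xi_1\wedge\xi_2,
\]
where $\Phi$ is the quadratic phase. The first term is removed by a normal form
\cite{Sh}. The second is a null form \cite{Kl}, which gains $|x|^{-1}$ at the cost
of a rotation. In the region $|x|\gtrsim t$, both gain the same factor
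$(t\mu\lambda^2)^{-1}$. In the remaining region the solution is smaller, since all
group velocities are at least $\sqrt g$. We then estimate the forcing in a
weighted $L^1$ norm, which gives the decay, and in a weighted $L^2$ norm, which
controls incoming waves.

Several ideas come from earlier work. Normal forms modulo null forms are used for
Klein-Gordon systems, see for example \cite{KOS}. The use of many rotation fields
follows \cite{DIPP}, and angular regularity is used for a similar dispersion
relation in \cite{GHN}. The fixed point formulation for the potential, and the
observation that only derivatives of the solution need sharp decay, are in
\cite{W1,W2}. Uniformly local estimates for $G(h)$ appear in \cite{ABZ2}. The good
unknown and energy estimates through time derivatives are standard \cite{La,RT}.

\subsection{The outline of this paper}
Section 2 contains the linear theory and Section 3 the energy estimate. Section 4
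sets up the bootstrap and the normal form. Sections 5 and 6 estimate the two
weighted norms, and Section 7 closes the argument.

\section{Preliminaries}

Implicit constants, and constants written $C_*$, may depend on $g,\delta,N$. The
letter $C$, in an exponent or a number of derivatives, denotes an absolute
constant independent of $N$. We fix
\[
s=0.55,\qquad\kappa=10^{-3}.
\]
The letters $\nu,\mu,\lambda$ denote dyadic frequencies. We write $f_\nu=P_\nu f$
and $k_\nu(x)=\nu^2\jb{\nu x}^{-20}$, and $\tilde P_\nu$ is a fattened projection.
\emph{In size estimates, a power of a frequency $\nu$ means that power of
$\min(\nu,1)$.} High frequencies are tracked by powers of $\jb\nu$.

For dyadic $T\ge2$ let $I_T=[T,2T]$, and let $I_1=[0,2]$. These intervals are
always intersected with the time interval under consideration. We abbreviate
$L^p(I_T;L^q(\R^2))$ to $L^pL^q$, and set
\[
\rho=T+|x|,\qquad f^{\inn}=f\,\mathbf 1_{|x|<c_0t},\qquad f^{\ex}=f-f^{\inn}.
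\]

\begin{lemma}\label{convex}
For $0<g<3$, $\Lambda$ extends to a smooth odd function. For $r>0$ it satisfies
$\Lambda'(r)\ge\sqrt g$ and $\Lambda''(r)\approx r\jb r^{-3/2}$.
\end{lemma}
\begin{proof}
In view of the expansions at $0$ and $\infty$, it suffices to show that
$\Lambda''>0$. Put $y=2r$, $q=y/\sinh y$ and $a=r^2/(g+r^2)$. Then
\[
4r^2\Lambda''/\Lambda=4a(2+q-a)+q^2+2q-1-2q^2\cosh y .
\]
The right side increases with $a\in(0,1)$, so we may take $g=3$, that is,
$a=y^2/(12+y^2)$. After multiplication by $(12+y^2)^2\sinh^2y$ it becomes
\[
(3y^4+72y^2-144)\sinh^2y+(6y^4+96y^2+288)\,y\sinh y+y^2(12+y^2)^2(1-2\cosh y).
\]
The Taylor series of this even function begins $8y^6+\frac{11}5y^8$. Write
$(n)_j=n!/(n-j)!$. For even $n\ge10$ the coefficient of $y^n/n!$ is
\[
2^{n-5}\big[3(n)_4+288(n)_2-2304\big]+6(n)_5+96(n)_3+288n
-2(n)_6-48(n)_4-288(n)_2 .
\]
It is positive, because $3\cdot2^{n-5}+6(n-4)>2(n-4)(n-5)+48$ and
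$2^{n-5}((n)_2-8)>(n)_2$.
\end{proof}

For a large absolute constant $C_0$, define
\[
\|F\|_{Y_\nu}=\sum_{b\le C_0}\|\jb{\nu x}^{-1/2}\Omega^bF\|_{L^1},\qquad
\|F\|_{Y'_t}=\sum_{b\le C_0}\|(1+t+|x|)^s\Omega^bF\|_{L^2}.
\]

\begin{lemma}\label{linear}
Let $(\p_t+i\Lambda)w=P_\nu F$ and $w(0)=P_\nu f$. Put
\[
\mathsf y=\|f\|_{Y_\nu}+\int\|F(t)\|_{Y_\nu}dt,\qquad
\mathsf y'=\|f\|_{Y'_0}+\int\|F(t)\|_{Y'_t}dt .
\]
Then, up to a factor $\jb\nu^C$, on $I_T$ we have
\begin{gather*}
\|w\|_{L^\infty L^2}\ls\nu\mathsf y,\qquad
\|w^{\ex}\|_{L^\infty L^\infty}\ls T^{-1}(\mathsf y+\mathsf y'),\qquad
\||x|^sw\|_{L^\infty L^2}\ls(T+\nu^{-1})^s\nu\mathsf y+\mathsf y',\\
\|w^{\inn}\|_{L^\infty L^2}+\|w^{\inn}\|_{L^2L^\infty}
\ls T^{-0.54}(\nu^{1-s}\mathsf y+\mathsf y').
\end{gather*}
\end{lemma}
\begin{proof}
We omit powers of $\jb\nu$. Stationary phase in the integral formula for the
Bessel function gives $J_n(z)=\sum_\pm e^{\pm iz}a_n^\pm(z)$, with
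$|a_n^\pm|+|z\p_za_n^\pm|\ls\jb n^C\jb z^{-1/2}$ for $z\ge0$. Expand
$F=\sum F_n(r)e^{in\arg x}$. The $n$-th mode of $e^{-i\tau\Lambda}P_\nu F$ is
\[
\iint e^{-i\tau\Lambda(\varrho)}\varphi(\varrho/\nu)J_n(\varrho|x|)J_n(\varrho r)
F_n(r)\,r\varrho\,dr\,d\varrho,
\]
where $\varphi$ is the symbol of $P_1$. We apply van der Corput's lemma in
$\varrho$, using Lemma \ref{convex}. The powers of $n$ are absorbed by $\Omega^b$,
and we get
\begin{equation}\label{disp}
|e^{-i\tau\Lambda}P_\nu F(x)|\ls(\tau|x|)^{-1/2}\|F\|_{Y_\nu}.
\end{equation}
The same Bessel bounds give $|\widehat F|\ls\|F\|_{Y_\nu}$ for $|\xi|\approx\nu$.
Together with Cauchy-Schwarz, they yield
\begin{equation}\label{sob}
\|\tilde P_\nu F\|_{L^2}\ls\nu\|F\|_{Y_\nu},\qquad
|P_\nu F(x)|\ls|x|^{-1/2}\sum_{b\le C_0}\|\Omega^bF\|_{L^2}.
\end{equation}

Let $K_\tau$ be the kernel of $e^{-i\tau\Lambda}P_\nu$. Since
$\Lambda'\ge\sqrt g$, integration by parts gives
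\begin{equation}\label{nonst}
|K_\tau(x)|\ls\nu^2\jb{\nu\tau}^{-10}\qquad\text{for }|x|\le\sqrt g\,\tau/2 .
\end{equation}
Combined with \eqref{disp}, this gives $|K_\tau|\ls\jb\tau^{-1}$. By the $TT^*$
argument,
\begin{equation}\label{stri}
\|e^{-it\Lambda}P_\nu F\|_{L^2L^\infty}\ls(\log2T)^{1/2}\|F\|_{L^2}.
\end{equation}

The first assertion of the lemma follows from \eqref{sob}. The symbol of
$e^{-i\tau\Lambda}P_\nu$ is bounded and has Lipschitz constant $O(\tau+\nu^{-1})$.
The difference quotient formula for the $\dot H^s_\xi$ norm therefore gives
\[
\||x|^se^{-i\tau\Lambda}P_\nu F\|_{L^2}
\ls\||x|^sF\|_{L^2}+(\tau+\nu^{-1})^s\|\tilde P_\nu F\|_{L^2},
\]
and the third assertion follows.

The other two assertions follow from Bernstein's inequality if $T=1$. Let $T\ge2$,
and regard $f$ as a forcing at time $0$. Call \emph{near} the part of the forcing
at points $(t',y)$ with $t'\le T/2$ and $|y|\le c_0T$. The rest, together with its
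rotations, has $L^1_tL^2_x$ norm $O(T^{-s}\mathsf y')$. Its contribution is
controlled by \eqref{sob}, \eqref{stri} and Minkowski's inequality.

For the near part, $\tau=t-t'\in[T/2,2T]$, so \eqref{disp} gives the exterior
bound. If $|x|<c_0t$, then $|x-y|\le\sqrt g\,\tau/2$. By \eqref{nonst}, the near
part then contributes at most $\nu^2\jb{\nu T}^{-9}\mathsf y$ pointwise. This
implies both interior bounds.
\end{proof}

\section{The energy estimate}

Write $U=(h,\psi)$ and $W=(h,\nabla\psi)$. Write \eqref{ww} as
$\p_tU=\fF(U)=LU+\fN(U)$, with $L$ the linear part. Put
\[
\|U\|_{X^\sigma}=\|h\|_{H^{\sigma+1}}+\|\nabla\psi\|_{H^{\sigma-1/2}}
\approx\|u\|_{H^\sigma},\qquad S=\|U\|_{X^{3N/2}},\qquad R=\|\Omega^NU\|_{X^0},
\]
and
\[
\cC=\|\nabla W\|_{W^{N-1,\infty}}+\|W\|^2_{W^{N,\infty}},\qquad
\cC'=\sum_{b\le N/2}\|\Omega^bW\|_{W^{5,\infty}}.
\]

\begin{proposition}\label{energy}
Let $U$ be a Schwartz solution for which $\|W\|_{W^{N,\infty}}+\cC'$ is small.
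Then
\[
S(t)\ls e^{C_*\int_0^t\cC}S(0),\qquad
R(t)\ls e^{C_*\int_0^t\cC}\Big(R(0)
+\int_0^t\cC'\big(R^{1-1/N}S^{1/N}+S\big)dt'\Big).
\]
\end{proposition}

\subsection{The local structure of the nonlinearity}
Set $y=z+(1+z)h$, so that the fluid becomes the strip $\Sigma=\R^2\times(-1,0)$.
Let $E$ be the $(x,z)$-gradient of the potential. Then $\dv_{x,z}((I+A)E)=0$,
where
\[
I+A=\begin{pmatrix}(1+h)I&-(1+z)\nabla h\\
-(1+z)\nabla h^{T}&\frac{1+(1+z)^2|\nabla h|^2}{1+h}\end{pmatrix}.
\]
Moreover,
\[
G(h)\psi=((I+A)E)_z\big|_{z=0}=-\dv J,\qquad J=\int_{-1}^0((I+A)E)_x\,dz .
\]

Let $\beta_j=\beta(\cdot-j)$, $j\in\mathbb Z^2$, be a smooth partition of unity in
$x$. For $c>0$ put
\[
[f]_\sigma(x)=\sum_je^{-c|x-j|}\|\beta_jf\|_{H^\sigma},\qquad
\lo U_\sigma=[h]_{\sigma+1}+[\nabla\psi]_{\sigma-1/2}.
\]

\begin{lemma}\label{local}
Let $\|W\|_{W^{5,\infty}}$ be small. For each $m\ge1$ there is $c>0$ such that the
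$m$-th differentials at $U$, evaluated on $(U_1,\dots,U_m)$, satisfy
\begin{multline*}
\|\beta_jd^mE\|_{H^{\sigma+3/2}(\Sigma)}+\|\beta_jd^m(\fF_1,J)\|_{H^{\sigma+1}}
+\|\beta_jd^m\fF_2\|_{H^{\sigma+1/2}}\\
\ls\lo{U_1}_{\sigma+3/2}(j)\prod_{l\ge2}\lo{U_l}_4(j),\qquad0\le\sigma\le2 .
\end{multline*}
\end{lemma}
\begin{proof}
We have $E=E_0+\mathcal K(AE)$. Here $E_0$ is the gradient of the extension of
$\psi$ to the flat strip. The operator $\mathcal K$ is given by
$\mathcal KF=\nabla_{x,z}v$, where
\[
\Delta_{x,z}v=-\dv_{x,z}F,\qquad v|_{z=0}=0,\qquad(\p_zv+F_z)|_{z=-1}=0 .
\]
By elliptic regularity, for $\sigma'\ge0$ the operator $\mathcal K$ is bounded on
$H^{\sigma'}(\Sigma)$, and $\nabla\psi\mapsto E_0$ is bounded from
$H^{\sigma'-1/2}$ to $H^{\sigma'}(\Sigma)$. Expand in the eigenfunctions
$\cos((n+\frac12)\pi(1+z))$. This shows that, for $|x-x'|\ge1$, the kernels of
both operators and their derivatives are $O(e^{-|x-x'|})$. Hence both are bounded
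for the norms $[\,\cdot\,](j)$, uniformly in $j$ and in $0<c\le1/2$. For
$\sigma'\le4$, multiplication by $A$ has norm $O(\|h\|_{W^{5,\infty}})$. So
$(I-\mathcal KA)^{-1}$ is bounded as well, by a Neumann series.

Each term of $d^mE$ is obtained from the flat extension of $\psi$, or of one
$\psi_l$, by applying $(I-\mathcal KA)^{-1}$, $\mathcal K$, and multiplications by
differentials of $A$. For $0\le\sigma'\le4$ we have
$[ff']_{\sigma'}\ls[f]_{\sigma'}[f']_4$, where the exponent $c$ on the left is the
sum of those on the right. Take $c=1/(2m+2)$. Estimate in $H^4$ until the factor
containing $U_1$ is reached, and in $H^{\sigma+3/2}$ afterwards. This bounds
$d^mE$. The other bounds follow from the trace theorem, the product rule and
\eqref{ww}.
\end{proof}

Squaring and summing over $j$ gives
\begin{equation}\label{tame}
\|d^m\fF(U)(U_1,\dots,U_m)\|_{X^\sigma}
\ls\|U_1\|_{X^{\sigma+3/2}}\prod_{l\ge2}\sup_x\lo{U_l}_4,\qquad0\le\sigma\le2 .
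\end{equation}
The map $\fF$ commutes with translations and rotations. Therefore $\p_t$, $\p_x$
and $\Omega$ act on $\fF(U)$ by the chain rule. We apply this also to
\[
\fN(U)=\int_0^1(1-\tau)\,d^2\fF(\tau U)(U,U)\,d\tau
\]
and to the cubic Taylor remainder.

\begin{lemma}\label{timeder}
Under the assumptions of Proposition \ref{energy},
$\sup_x\lo{\p_t^j\p^\alpha U}_4\ls\cC$ whenever $j\ge1$ and
$3j/2+|\alpha|\le3N/4$. Moreover,
\[
S\approx\sum_{j\le N}\|\p_t^jU\|_{X^{3(N-j)/2}}
\approx\sum_{j\le N}\|\p_t^jU\|_{X^0}.
\]
\end{lemma}
\begin{proof}
Give $\p_t$ the order $3/2$ and $\p_x$ the order $1$, and use
\begin{equation}\label{rec}
\p_t^{j+1}U=L\p_t^jU+\p_t^j\fN(U).
\end{equation}
To estimate $\p_t^j\fN$ at half-integer regularity, we expand $\p_t^j\p^\alpha\fN$
by the chain rule and apply Lemma \ref{local} with $\sigma\le1$. We take $U_1$ to
be the factor of highest order. The other factors then carry at most half of the
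derivatives.

Induction on $j$ gives $\sup_x\lo{\p_t^jU}_\sigma\ls\|W\|_{W^{N,\infty}}$ for
$\sigma\ge1/2$ and $3j/2+\sigma\le3N/4+4$. It also shows that $\p_t^jU-L^jU$ is
quadratically small in these norms. Since $LU=(G_0\psi,(\Delta-g)h)$, the norms of
$L^jU$ with $j\ge1$ are bounded by $\|\nabla W\|_{W^{N-1,\infty}}$. This proves
the first claim.

Let $\tilde S$ be the middle sum in the second claim. By \eqref{tame},
\[
\sum_{j<N}\|\p_t^j\fN\|_{X^{3(N-1-j)/2}}\ls\|W\|_{W^{N,\infty}}\tilde S .
\]
Also, $\|LU\|_{X^\sigma}+\|U\|_{X^0}\approx\|U\|_{X^{\sigma+3/2}}$. We use
\eqref{rec} upward in $j$ for one equivalence and downward for the other, and
absorb the small term.
\end{proof}

\subsection{The linearized system}
\begin{lemma}\label{lin}
There is a quadratic form $\mathcal E_t(\dot U)\approx\|\dot U\|_{X^0}^2$ such
that every Schwartz solution of $\p_t\dot U=d\fF(U)\dot U+f$ satisfies
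$\frac d{dt}\mathcal E^{1/2}\ls\cC\mathcal E^{1/2}+\|f\|_{X^0}$.
\end{lemma}
\begin{proof}
Let $v=\nabla_{x,y}\phi$, and let $(V,B)$ be its trace on the surface. Thus
$B=(\p_th+\nabla h\cdot\nabla\psi)/(1+|\nabla h|^2)$ and
$V=\nabla\psi-B\nabla h$. The shape derivative formula \cite[Theorem 3.21]{La}
reads
\begin{equation}\label{shape}
(dG(h)\dot h)\psi=-G(h)(B\dot h)-\dv(V\dot h).
\end{equation}
In terms of the good unknown $\omega=\dot\psi-B\dot h$, the system becomes
\[
\p_t\dot h=G(h)\omega-\dv(V\dot h)+f_1,\qquad
(\p_t+V\cdot\nabla)\omega=-\mathcal L\dot h-a\dot h+f_2-Bf_1 .
\]
Here $a=\p_tB+V\cdot\nabla B$, $\mathcal L=g-\dv\mathcal A\nabla$, and
$\mathcal A$ is the Hessian of $p\mapsto\sqrt{1+|p|^2}$ at $p=\nabla h$. Put
\[
\mathcal E=\tfrac12\int\omega G(h)\omega+\dot h\,\mathcal L\dot h\,dx .
\]
The Dirichlet principle on $\Sigma$ gives $\mathcal E\approx\|\dot U\|^2_{X^0}$
and $\|G(h)\omega\|_{H^{-1/2}}\ls\mathcal E^{1/2}$.

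Let $\omega^\sharp$ be the harmonic extension of $\omega$, with the Neumann
condition on the bottom. The transport theorem for the divergence free field $v$
gives
\[
\frac d{dt}\,\frac12\int\omega G(h)\omega
=\int G(h)\omega\,(\p_t+V\cdot\nabla)\omega
-\iint\nabla\omega^\sharp\cdot(\nabla v)\nabla\omega^\sharp .
\]
The terms $\pm\int G(h)\omega\,\mathcal L\dot h$ cancel in $d\mathcal E/dt$. Apart
from terms bounded by $\|f\|_{X^0}\mathcal E^{1/2}$, what remains is
\[
-\iint\nabla\omega^\sharp\cdot(\nabla v)\nabla\omega^\sharp
-\int a\dot h\,G(h)\omega-\int\dv(V\dot h)\,\mathcal L\dot h
+\frac12\int\p_t\mathcal A\nabla\dot h\cdot\nabla\dot h .
\]
We integrate by parts in the third term. The total is then bounded by $\mathcal E$
times
\[
\|\nabla v\|_{L^\infty}+\|a\|_{W^{1,\infty}}+\|\nabla V\|_{W^{1,\infty}}
+\|(\p_t,V\cdot\nabla)\mathcal A\|_{L^\infty}.
\]
This quantity is $O(\cC)$. For the last three terms this follows from
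Lemma \ref{timeder}. For the first, $\nabla_{x,z}E_0$ is controlled by
$\nabla^2\psi$, and $E-E_0$ is quadratic in $C^1(\overline\Sigma)$ by
Lemma \ref{local}.
\end{proof}

\subsection{Proof of Proposition \ref{energy}}
For $1\le j\le N$, the function $\p_t^jU$ solves the linearized system. Its source
$f$ is a sum of terms $d^m\fF(U)(\p_t^{j_1}U,\dots,\p_t^{j_m}U)$ with $m\ge2$,
$j_l\ge1$ and $\sum j_l=j$. The largest $j_l$ is at most $N-1$, and the others are
at most $N/2$. So \eqref{tame} and Lemma \ref{timeder} give
$\|f\|_{X^0}\ls\cC S$. Since $\mathcal H\approx\|U\|^2_{X^0}$ is conserved,
Lemma \ref{lin} and Gronwall's inequality bound $S$.

In the same way, $\Omega^NU$ solves the linearized system with
$\|f\|_{X^0}\ls\cC'\sum_{b<N}\|\Omega^bU\|_{X^{3/2}}$. Plancherel's theorem and
H\"older's inequality give
\begin{equation}\label{mixed}
\|\Omega^bU\|_{X^{3(N-b)/2}}\ls R^{b/N}S^{1-b/N}.
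\end{equation}
The bound for $R$ follows. \qed

\section{The set-up of the weighted norm estimates}

\subsection{The bootstrap assumption}
For a function indexed by the frequency $\nu$, define
\[
|f_\nu|_n=\sum_{b\le n}\jb\nu^{3(n-b)/2}|\Omega^bf_\nu| .
\]
We call $n$ the level, and fix $n_1=2N/3$ and $n_2=3N/4$. Let $U$ be a Schwartz
solution on $[0,T_*]$. Let $Z$ be the least constant such that, for all $\nu$, $T$
and $t\in I_T$, the function $\cU=|u_\nu|_{n_2}$ satisfies
\begin{equation}\label{Z}
\begin{gathered}
\|\cU\|_{L^2}\le Z\nu^{1-\kappa},\qquad
\|\cU^{\ex}\|_{L^\infty}\le Z\jb t^{-1}\nu^{-\kappa},\qquad
\||x|^s\cU\|_{L^2}\le Z(\jb t^s\nu^{1-\kappa}+\nu^{1/4}),\\
\|\cU^{\inn}\|_{L^2}\le Z\jb t^{-0.54}\nu^{1/4},\qquad
\|\cU^{\inn}\|_{L^2L^\infty}\le ZT^{-0.54}\nu^{1/4}.
\end{gathered}
\end{equation}
The bootstrap assumption is
\begin{equation}\label{boot}
Z+\sup_{t\le T_*}(1+t)^{-\delta}(S+R)\le\ep_1:=\ep_0^{3/4}.
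\end{equation}

Let $C_1$ be an absolute constant, much larger than all the constants $C$ below.
Choose $N$ so large that $\vartheta:=(C_1+2)/(N-1-n_2)\le\kappa/100$. We treat two
levels at once:
\[
(n,\theta)=(n_2,\kappa/10)\quad\text{or}\quad(n,\theta)=(n_1,0),\qquad
\cU_\nu:=|u_\nu|_{n+C_1}.
\]
The first level closes the bootstrap for $Z$. The second removes the low frequency
loss from the decay, as needed in the estimate of $R$.

\begin{lemma}\label{inputs}
Under \eqref{boot},
\begin{gather}
\|\cU_\nu\|_{L^\infty L^2}+T^{1/2}\|\cU_\nu\|_{L^\infty L^\infty}
\ls\ep_1T^\theta\nu^{1-2\kappa},\label{H1}\\
\|\cU^{\ex}_\nu\|_{L^\infty L^\infty}+T^{-1/2}\|\cU_\nu\|_{L^2L^\infty}
\ls\ep_1T^{-1+\theta}\nu^{-\kappa},\label{H2}\\
\|\cU^{\inn}_\nu\|_{L^\infty L^2}+\|\cU^{\inn}_\nu\|_{L^2L^\infty}
\ls\ep_1T^{-0.54+\theta}\nu^{1/5},\label{H3}\\
\|\jb x^{-1/2}\cU_\nu\|_{L^\infty L^2}\ls\ep_1T^{-1/2+\theta}\nu^{1/5},\label{H4}\\
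\|\rho^{s-\vartheta}\cU_\nu\|_{L^\infty L^2}
\ls\ep_1T^\kappa(T^s\nu^{1-2\kappa}+\nu^{1/5}),\label{H5}\\
\|\rho^\vartheta\cU^{\ex}_\nu\|_{L^\infty L^\infty}
+T^{-1/2}\|\rho^\vartheta\cU_\nu\|_{L^2L^\infty}
\ls\ep_1T^{-1+\kappa}\nu^{-\kappa}.\label{H6}
\end{gather}
\end{lemma}
\begin{proof}
We first prove the $L^2$ bound in \eqref{H1}, the exterior bound in \eqref{H2},
and \eqref{H3} and \eqref{H5}. We prove them at level $n+C_1+1$, where the extra
level pays for Bernstein's inequality at high frequency. For $n=n_1$ they are
contained in \eqref{Z}.

Let $n=n_2$. Decompose $u_\nu$ into dyadic angular frequencies $l\ge1$. These
projections are averages of rotations, so they are bounded for all the norms in
\eqref{Z}. Each piece obeys \eqref{Z} with the extra factor
$(\jb\nu^{3/2}+l)^{-n_2}$. By \eqref{mixed} and Bernstein's inequality, its
unweighted norms are also $O(\ep_1T^{3/2}(\jb\nu^{3/2}+l)^{1-N})$. Take the
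geometric mean with weights $1-\vartheta$ and $\vartheta$, and sum over $l$. For
the weighted norm use
$\|\rho^{s-\vartheta}f\|_{L^2}\le\|\rho^sf\|_{L^2}^{1-\vartheta}\|f\|_{L^2}^\vartheta$.
This gives the four bounds.

The rest of \eqref{H2}, and \eqref{H4}, follow by splitting into the two regions.
Next, $\cU_\nu\ls k_\nu*\cU_\nu^{\inn}+k_\nu*\cU_\nu^{\ex}$. Bound the first term
by Bernstein's inequality and \eqref{H3}. Bound the second by the geometric mean
of \eqref{H2} and Bernstein's inequality. This completes \eqref{H1}.

Finally, \eqref{H5} and Bernstein's inequality give
$\|\rho^{s-\vartheta}\cU_\nu\|_{L^\infty}\ls\ep_1T$. Interpolation with
\eqref{H2} gives the first part of \eqref{H6}. The second part follows from the
first and \eqref{H3}.
\end{proof}

Let $c>0$ be admissible in Lemma \ref{local} for all $m\le2N$, and put
\[
\cM_\nu=\jb\nu^{-2}e^{-c|\cdot|}*k_\nu*\cU_\nu,\qquad\cM=\sum_\nu\cM_\nu,\qquad
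\cR_\nu=T\,|P_\nu\cN|_{n+\lfloor C_1/2\rfloor}.
\]
By local Sobolev embedding, $\lo{\Omega^b\p^\alpha U}_4\ls\cM$ whenever
$b+2|\alpha|/3\le n+C_1-C$. Also, $\cM\ls1$ by \eqref{H1}. Now
\[
\cN=(g+|D|^2)^{1/2}\fN_1+iG_0^{1/2}\fN_2,
\]
and every differential of $\fN_1$ is the divergence of the corresponding
differential of the nonlinear part of $-J$. So both terms gain a factor $\nu$ at
low frequency. If $\cN^{\ge3}$ denotes the cubic and higher part of $\cN$,
Lemma \ref{local} yields
\begin{equation}\label{point}
\cR_\nu\ls T\nu\,k_\nu*\cM^2,\qquad
|\tilde P_\nu\cN^{\ge3}|_{n+C}\ls\nu\,k_\nu*\cM^3 .
\end{equation}

\begin{lemma}\label{MR}
We have
\begin{gather}
\|\cM\|_{L^\infty L^2}+T^{1/2}\|\jb x^{-1/2}\cM\|_{L^\infty L^2}
\ls\ep_1T^\theta,\label{M1}\\
\|\rho^{s-\vartheta}\cM\|_{L^\infty L^2}\ls\ep_1T^{s+\kappa},\qquad
\|\rho^\vartheta\cM\|_{L^2L^\infty}\ls\ep_1T^{-1/2+2\kappa},\label{M2}\\
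T^{-1/2}\|\cR_\nu\|_{L^2L^2}+\|\jb x^{-1/2}\cR_\nu\|_{L^2L^2}
\ls\ep_1^2T^{2\theta}\nu .\label{R1}
\end{gather}
If $T\nu\gtrsim1$, then also
\begin{equation}\label{R2}
\|\rho^{s-\vartheta}\cR_\nu\|_{L^2L^2}\ls\ep_1^2T^{1/2+s+3\kappa}\nu,\qquad
\|\rho^\vartheta\cR_\nu\|_{L^1L^\infty}\ls\ep_1^2T^{4\kappa}.
\end{equation}
\end{lemma}
\begin{proof}
Convolution with $k_\nu$ is dominated by the maximal function, which is bounded on
$L^2(\jb x^{-1}dx)$. So \eqref{M1} follows by summing \eqref{H1} and \eqref{H4}.

For \eqref{M2} we use $\rho(x)\ls\jb{\nu y}(\rho(x-y)+\nu^{-1})$. The first bound
then follows from \eqref{H1} and \eqref{H5}. For the second, sum \eqref{H6} over
$\nu\ge1/T$, and use Bernstein's inequality with \eqref{H1} and \eqref{H5} for
$\nu<1/T$.

For \eqref{R1}, write $\cM^2\le2\sum_{\nu_1\ge\nu_2}\cM_{\nu_1}\cM_{\nu_2}$.
Estimate the first factor in $L^2L^\infty$ by \eqref{H2}, and the second in
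$L^\infty L^2$ by \eqref{H1} or \eqref{H4}. The resulting sum of
$\nu_1^{-\kappa}\nu_2^{1/5}\jb{\nu_1}^{-2}$ converges. Finally, \eqref{R2} follows
from \eqref{point} and \eqref{M2}.
\end{proof}

\subsection{Analysis of the phases}
By \eqref{shape}, the quadratic parts of $\fN_1$ and $\fN_2$ are
\[
-\dv(h\nabla\psi)-G_0(hG_0\psi)\qquad\text{and}\qquad
-\tfrac12|\nabla\psi|^2+\tfrac12(G_0\psi)^2 .
\]
Let $Q_m$ be the bilinear operator with symbol $m(\xi_1,\xi_2)$ and output
frequency $\xi=\xi_1+\xi_2$. A \emph{triple} $(\nu,\nu_1,\nu_2)$ lists possible
dyadic sizes of $(\xi,\xi_1,\xi_2)$, ordered so that $\nu_1\ge\nu_2$. Set
$\lambda=\nu_1$, $\mu=\min(\nu,\nu_2)$ and $\eta=\xi_1$. There are two cases:
\[
\text{(I)}\quad\nu_2=\mu,\ \ \nu\approx\lambda,\ \ \zeta:=\xi_2;\qquad\qquad
\text{(II)}\quad\nu=\mu,\ \ \nu_2\approx\lambda,\ \ \zeta:=-\xi .
\]
In both cases $\nu\nu_2\approx\lambda\mu$, and the three frequencies have lengths
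$|\zeta|\approx\mu$ and $|\eta|\approx|\eta+\zeta|\approx\lambda$.

Let $\cS$ be the class of symbols supported in this region that satisfy
\[
|\p_\zeta^\alpha\p_\eta^{\alpha'}m|
\ls\jb\lambda^C\mu^{-|\alpha|}\lambda^{-|\alpha'|},\qquad|\alpha|+|\alpha'|\le50 .
\]
Fourier inversion shows that $|Q_m(f,f')|\ls\jb\lambda^C\sQ(|f|,|f'|)$ for
$m\in\cS$, also when the bounds hold for one derivative fewer. Here $\sQ$ denotes
an operator, depending only on the triple, of the form
\begin{equation}\label{Q}
\sQ(f,f')(x)=\iint\mathsf k(y_1,y_2)f(x-y_1)f'(x-y_2)\,dy_1dy_2,\quad
\iint\mathsf k\,(1+\nu|y_1|+\mu|y_2|)^5\ls1,
\end{equation}
with $\mathsf k\ge0$.

Write $u^+=u$ and $u^-=\bar u$. The quadratic part of $\tilde P_\nu\cN$ is a sum,
over triples and signs, of terms $Q_m(u^{\iota_1}_{\nu_1},u^{\iota_2}_{\nu_2})$
with rotation invariant symbols $m\in\nu\cS$. The phase of such a term is
\[
\Phi=\Lambda(|\xi|)-\iota_1\Lambda(|\xi_1|)-\iota_2\Lambda(|\xi_2|).
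\]

\begin{lemma}\label{division}
On the region of each triple there are rotation invariant functions $p$ and $q$
such that
\[
1=p\,\Phi+q\,\xi_1\wedge\xi_2,\qquad mp\in\frac\nu{\mu\lambda^2}\cS,\qquad
mq\in\frac\nu{\mu\lambda^3}\cS .
\]
\end{lemma}
\begin{proof}
Put $a=|\eta|$, $b=|\zeta|$, $z=\eta\cdot\zeta/(ab)$ and
$\ell(z)=(a^2+b^2+2abz)^{1/2}$. Then
\[
\Phi=\Psi(z):=\pm\Lambda(\ell(z))\pm\Lambda(a)\pm\Lambda(b).
\]
If the first two signs agree and $\mu\ll\lambda$, then $|\Phi|\gtrsim\lambda$, and
we take $p=1/\Phi$ and $q=0$. In all other cases, $\Psi$ and its derivatives under
$a\p_a$, $b\p_b$, $\p_z$ are $O(\jb\lambda^C\mu)$ wherever $\ell\approx\lambda$.

Choose cutoffs $\gamma_\pm(z)$ equal to $1$ near $\pm1$. Take them so narrow that,
on their supports within the region, $\ell\approx\lambda$ on the whole interval
from $z$ to $\pm1$. At $z=\pm1$ the three lengths have the form $r,r',r+r'$, with
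$\min(r,r')\approx\mu$ and $r+r'\approx\lambda$. By Lemma \ref{convex},
\[
\Lambda(r+r')-\Lambda(r)-\Lambda(r')
=rr'\int_0^1\!\!\int_0^1\Lambda''(\tau r+\tau'r')\,d\tau d\tau'
\gtrsim\mu\lambda^2 .
\]
Since $\Lambda''$ is smooth and odd, the same formula bounds the derivatives of
this expression under $a\p_a$, $b\p_b$ by $\jb\lambda^C\mu\lambda^2$. For signs
other than these and their opposites,
$|\Psi(\pm1)|\ge2\Lambda(\min(r,r'))\gtrsim\mu$. Hence
\[
p=\sum_\pm\gamma_\pm(z)/\Psi(\pm1)
\]
has the required bounds.

The function $1-p\Psi$ and its derivatives are $O(\jb\lambda^C\lambda^{-2})$, and
it vanishes at $z=\pm1$. So its quotient by $1-z^2=(\xi_1\wedge\xi_2)^2/(ab)^2$
obeys the same bounds. We take
\[
q=\frac{\xi_1\wedge\xi_2}{(ab)^2}\cdot\frac{1-p\Psi}{1-z^2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{null}
If $m\in\cS$ is rotation invariant, then
\[
|x|\,|Q_{m\,\xi_1\wedge\xi_2}(f,f')|
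\ls\jb\lambda^C\lambda\,\sQ(|f|+|\Omega f|,|f'|+|\Omega f'|).
\]
\end{lemma}
\begin{proof}
For every vector $e$,
\[
(\xi_1\wedge\xi_2)e=(e\cdot\xi_2)\xi_1^\perp-(e\cdot\xi_1)\xi_2^\perp .
\]
Let $\Omega_i=\xi_i^\perp\cdot\nabla_{\xi_i}$, so that $\Omega_2m=-\Omega_1m$. We
pair with a test function of $\xi_1+\xi_2$ and integrate by parts in $\Omega_1$
and $\Omega_2$. With integrals taken over $\xi_1+\xi_2=\xi$, this gives
\[
e\cdot\nabla_\xi\int(\xi_1\wedge\xi_2)m\hat f\hat f'
=\int(e\cdot\xi)(\Omega_1m)\hat f\hat f'
+(e\cdot\xi_2)m\,\widehat{\Omega f}\hat f'
-(e\cdot\xi_1)m\hat f\,\widehat{\Omega f'} .
\]
The last two symbols have size $\lambda$. So does the first: in case (I),
$\Omega_1$ costs $O(1)$, and in case (II) it costs $\lambda/\mu$ while
$|\xi|\approx\mu$.
\end{proof}

\subsection{The good variable}
Let $\chi_1$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$.
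For each triple put
\[
K=T\mu\lambda^2,\qquad
\chi=\chi_1(t\mu\lambda^2)\,\chi_1\Big(\frac{4|x|}{c_0t}\Big),\qquad m'=-imp,
\]
where $\mu$ and $\lambda$ are truncated at $1$, as in our convention. Define
\[
\cB_\nu=\sum\chi\,Q_{m'}(u^{\iota_1}_{\nu_1},u^{\iota_2}_{\nu_2}),\qquad
w_\nu=u_\nu-P_\nu\cB_\nu .
\]
Note that $\cB_\nu=0$ for $t\le1$. Let $\tilde\Lambda$ be $\Lambda$ times a smooth
cutoff to $|\xi|\approx\nu$ that equals $1$ on the support of $\tilde P_\nu$. By
Lemma \ref{division}, $(\p_t+i\Lambda)w_\nu=P_\nu F_\nu$, where
\begin{multline*}
F_\nu=\tilde P_\nu\cN^{\ge3}+\sum\Big\{(1-\chi)Q_m+\chi Q_{mq\,\xi_1\wedge\xi_2}
-(\p_t\chi+i[\tilde\Lambda,\chi])Q_{m'}\\
-\chi Q_{m'}(\cN^{\iota_1}_{\nu_1},u^{\iota_2}_{\nu_2})
-\chi Q_{m'}(u^{\iota_1}_{\nu_1},\cN^{\iota_2}_{\nu_2})\Big\}.
\end{multline*}
The omitted arguments are $(u^{\iota_1}_{\nu_1},u^{\iota_2}_{\nu_2})$.

Let $\sum'$ denote the sum over triples with fixed $\nu$, weighted by
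$\jb\lambda^{-2}$.

\begin{lemma}\label{majorant}
For $t\in I_T$,
\begin{align}
|F_\nu|_{n+C}\ls{}&\nu\,k_\nu*\cM^3
+{\sum}'\nu\jb K^{-1}\sQ(\cU_\lambda,\cU_{\nu_2})
+{\sum_{K\gtrsim1}}'\nu\,\sQ(\cU^{\inn}_\lambda,\cU^{\inn}_{\nu_2})\notag\\
&+{\sum_{K\gtrsim1}}'\nu K^{-1}\big(\sQ(\cR_\lambda,\cU_{\nu_2})
+\sQ(\cU_\lambda,\cR_{\nu_2})\big),\label{F}\\
|\cB_\nu|_{n+C}\ls{}&{\sum_{K\gtrsim1}}'\nu TK^{-1}
\sQ(\cU_\lambda,\cU_{\nu_2}).\label{B}
\end{align}
\end{lemma}
\begin{proof}
The field $\Omega$ commutes with $\chi$ and $\tilde\Lambda$, and obeys the Leibniz
rule on rotation invariant bilinear operators. Since $\nu\ls\lambda$, the spare
levels in $\cU_\lambda$ and $\cR_\lambda$ absorb all powers of $\jb\lambda$.

On the support of $\chi$ we have $K\gtrsim1$ and $|x|\gtrsim T$, and $m'$ has size
$\nu T/K$. This gives \eqref{B} and the terms with $\cR$. By Lemma \ref{null}, the
null form has size $\nu(\mu\lambda^3)^{-1}\lambda/T=\nu/K$. We have
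$|\nabla_{t,x}\chi|\ls1/T$, so the kernel of $[\tilde\Lambda,\chi]$ is bounded by
$T^{-1}\jb\nu^Ck_\nu(x-y)$. Hence the terms in which $\chi$ is differentiated also
have size $\nu/K$.

It remains to treat $(1-\chi)Q_m$. For $K\le2$ it is bounded by the first sum. For
$K\ge2$ it is supported in $|x|\le c_0t/2$. Then either both inputs in \eqref{Q}
are evaluated in the interior region, or some $|y_i|\ge c_0t/2$. In the latter
case the moment bound in \eqref{Q} gains $(T\mu)^{-1}\le K^{-1}$.
\end{proof}

We will repeatedly use the following bound for sums over dyadic times:
\begin{equation}\label{sumT}
\sum_T\jb K^{-1}T^\sigma\ls_\sigma(\mu\lambda^2)^{-\sigma},\qquad0<\sigma<1 .
\end{equation}

\section{The estimate of the weighted $L^1$ norm}

\begin{proposition}\label{L1}
At both levels,
$\displaystyle\int_0^{T_*}\|\jb{\nu x}^{-1/2}|F_\nu|_{n+C}\|_{L^1}\,dt
\ls\ep_1^2\nu^{-3\theta}$.
\end{proposition}
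\begin{proof}
We estimate the terms of \eqref{F} on $I_T$. The moments in \eqref{Q} let us move
the weight onto the first input, and $\jb{\nu x}^{-1/2}\ls\nu^{-1/2}\jb x^{-1/2}$.

By \eqref{M1} and \eqref{M2}, the cubic term contributes
$\ep_1^3\nu^{1/2}T^{-1/2+3\kappa}$. By \eqref{H3}, with the weight discarded, each
interior term contributes $\ep_1^2\nu T^{-0.08+2\theta}(\lambda\nu_2)^{1/5}$. Both
are summable, with total $O(\ep_1^2)$.

For the remaining terms we apply Cauchy-Schwarz in $(t,x)$, with \eqref{H1},
\eqref{H4} and \eqref{R1}. Each contributes at most
\[
\ep_1^2\jb K^{-1}T^{1/2+3\theta}\nu^{1/2}\lambda^{1/5}\nu_2^{1-2\kappa}.
\]
By \eqref{sumT}, the sum over $T$ is at most $\ep_1^2\mu^{0.49}\lambda^{-0.31}$ in
case (I) and $\ep_1^2\nu^{-3\theta}\lambda^{0.19}$ in case (II). In case (I) we
sum over $\mu\ls\lambda\approx\nu$, and in case (II) over $\lambda\gtrsim\nu$.
\end{proof}

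\section{The estimate of the weighted $L^2$ norm}

In this section $n=n_2$. Put
\[
\Theta=T^{5\kappa}\mu^{-2\kappa}\nu\,
\big[(T+\mu^{-1})^s\nu_2^{1-2\kappa}+\nu_2^{1/5}\big].
\]
By \eqref{sumT} and $\nu\nu_2\approx\lambda\mu$,
\begin{equation}\label{Theta}
{\sum}'\sum_T\jb K^{-1}\Theta
\ls{\sum}'\big(\mu^{0.44}\lambda^{-0.11}+\nu^{4/5}(\lambda\mu)^{0.19}\big)
\ls\nu^{1/4}.
\end{equation}

\subsection{The forcing}
\begin{proposition}\label{L2}
$\displaystyle\sum_T\|\rho^s|F_\nu|_{n+C}\|_{L^1L^2}\ls\ep_1^2\nu^{1/4}$.
\end{proposition}
\begin{proof}
By \eqref{M2}, the cubic term contributes $\ep_1^3\nu^{1-s}T^{s-1+5\kappa}$.

If $K\gtrsim1$, then $T\mu\gtrsim1$, so $\rho(x)\ls\jb{\mu y}\rho(x-y)$. By
\eqref{H3}, each interior term contributes
\[
\nu T^{s+1/2}\|\cU_\lambda^{\inn}\|_{L^2L^\infty}
\|\cU_{\nu_2}^{\inn}\|_{L^\infty L^2}
\ls\ep_1^2\nu T^{-0.03+2\theta}(\lambda\nu_2)^{1/5}.
\]
These two contributions are summable, with total $O(\ep_1^2\nu^{1/4})$.

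In the remaining terms we put $\rho^\vartheta$ on the first input and
$\rho^{s-\vartheta}$ on the second. When $T\mu\le1$, we first replace $\rho$ by
$\rho+\mu^{-1}$. The pairings are as follows.
\begin{itemize}
\item For $\sQ(\cU_\lambda,\cU_{\nu_2})$, use $L^1L^\infty\times L^\infty L^2$,
with \eqref{H6}, \eqref{H5} and \eqref{H1}.
\item For $\sQ(\cR_\lambda,\cU_{\nu_2})$, use $L^1L^\infty\times L^\infty L^2$,
with \eqref{R2} and \eqref{H5}.
\item For $\sQ(\cU_\lambda,\cR_{\nu_2})$, use $L^2L^\infty\times L^2L^2$, with
\eqref{H6} and \eqref{R2}.
\end{itemize}
Each of these terms contributes at most $\ep_1^2\jb K^{-1}\Theta$, and
\eqref{Theta} concludes the proof.
\end{proof}

\subsection{The normal form correction}
\begin{proposition}\label{corr}
The function $P_\nu\cB_\nu$ satisfies \eqref{Z} with a constant $O(\ep_1^2)$. In
addition,
\[
\||P_\nu\cB_\nu|_{n_2}\|_{L^\infty L^2}
+T^{1/2}\||P_\nu\cB_\nu|_{n_2}^{\ex}\|_{L^\infty L^\infty}
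\ls\ep_1^2T^{-s}\nu^{1/4}.
\]
\end{proposition}
\begin{proof}
Let $K\gtrsim1$ and $\sQ=\sQ(\cU_\lambda,\cU_{\nu_2})$. Pair $\cU_\lambda^{\ex}$
in $L^\infty$ with $\cU_{\nu_2}$ in $L^2$. Pair $\cU_\lambda^{\inn}$ in $L^2$ with
$\cU_{\nu_2}$ in $L^\infty$. For the $L^2L^\infty$ norm, use
$L^2L^\infty\times L^\infty L^\infty$. Lemma \ref{inputs} gives
\[
\|\sQ\|_{L^\infty L^2}+\|\sQ\|_{L^2L^\infty}
\ls\ep_1^2T^{-1+2\theta}\lambda^{-\kappa}\nu_2^{1-2\kappa}.
\]
We repeat the first two pairings with weights, using \eqref{H6} and \eqref{H5} on
the exterior part and $\rho\approx T$ on the interior part. This gives
$\nu T\|\rho^s\sQ\|_{L^\infty L^2}\ls\ep_1^2\Theta$. By \eqref{B} and
\eqref{Theta},
\[
\|\rho^s|\cB_\nu|_{n+C}\|_{L^\infty L^2}
+T^s\||\cB_\nu|_{n+C}\|_{L^2L^\infty}\ls\ep_1^2\nu^{1/4}.
\]
Since $K^{-1}T^{2\theta}\ls(\mu\lambda^2)^{-2\theta}$, we also have, in both cases
(I) and (II),
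\[
\||\cB_\nu|_{n+C}\|_{L^\infty L^2}
\ls\ep_1^2{\sum}'(\mu\lambda^2)^{-2\theta}\nu\lambda^{-\kappa}\nu_2^{1-2\kappa}
\ls\ep_1^2\nu^{1-\kappa}.
\]
The operator $P_\nu$ preserves these bounds, because $\cB_\nu=0$ unless
$T\nu\gtrsim1$. The exterior bound follows from the second estimate in
\eqref{sob}.
\end{proof}

\section{Proof of the main theorem}

\subsection{Schwartz solutions}
Assume first that the data are Schwartz, so that the local solution lies in
$H^\infty$. We check that it stays Schwartz while $\|W\|_{W^{5,\infty}}$ is small.

For $p\ge1$ and $r>0$, let $\varpi=(\jb x^{-2}+r^{-2})^{-p/2}$. Since $\Lambda^2$
is smooth in $\xi$, the symbol of $e^{tL}$ is smooth, with polynomially bounded
derivatives. So on bounded time intervals
\[
\|\varpi e^{tL}F\|_{L^2}\ls\sum_{|\alpha|\le p_1}\|\varpi\p^\alpha F\|_{L^2},
\]
where $p_1$ depends only on $p$. Lemma \ref{local}, Sobolev embedding and
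integration by parts give, for $|\alpha|\le p_1$,
\[
\|\varpi\p^\alpha\fN\|_{L^2}
\ls\sum_{|\alpha'|\le p_2}\|\varpi^{1/2}\p^{\alpha'}U\|^2_{L^4}
\ls\|\varpi U\|_{L^2}\|U\|_{H^{2p_2+2}}.
\]
The constants depend on Sobolev norms of $U$ but not on $r$. Duhamel's formula and
Gronwall's inequality bound $\|\varpi U\|_{L^2}$. Letting $r\to\infty$ and
interpolating proves the claim. In particular, the left side of \eqref{boot} is
finite and continuous in $T_*$.

\subsection{Improving the dispersive bounds}
By \eqref{data}, $|\tilde P_\nu u(0)|_{n_2+C}\ls k_\nu*D$ for some function
$D\ge0$ with $\|\jb xD\|_{L^2}\ls\ep_0$. Put $\ell_\nu=1+\log_+(1/\nu)$.
Cauchy-Schwarz gives
\[
\|\jb{\nu x}^{-1/2}k_\nu*D\|_{L^1}\ls\ep_0\ell_\nu^{1/2},
\]
and the inequalities of Young and H\"older give, up to a power of $\jb\nu$ that is
absorbed in the level,
\[
\|\jb x^sk_\nu*D\|_{L^2}
\ls\nu^{1/4}\|\jb x^sD\|_{L^{8/5}}+\nu^{0.9-s}\|D\|_{L^{20/19}}
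\ls\ep_0\nu^{1/4}.
\]

Apply Lemma \ref{linear} to $\jb\nu^{3(n-b)/2}\Omega^bw_\nu$ for $b\le n$. By
Propositions \ref{L1} and \ref{L2}, and since $\ep_1^2\le\ep_0$, we have
\[
\jb\nu^C\mathsf y\ls\ep_0(\ell_\nu^{1/2}+\nu^{-3\theta}),\qquad
\jb\nu^C\mathsf y'\ls\ep_0\nu^{1/4}.
\]
Now add Proposition \ref{corr}. At level $n_2$ we obtain $Z\ls\ep_0$. At level
$n_1$, where $\theta=0$, we obtain
\begin{equation}\label{sharp}
\||u_\nu|^{\ex}_{n_1}\|_{L^\infty L^\infty}\ls\ep_0T^{-1}\ell_\nu^{1/2}.
\end{equation}

\subsection{Improving the energy bounds}
By \eqref{Z} and Bernstein's inequality, $\|W\|_{W^{N,\infty}}+\cC'\ls\ep_0$. So
Proposition \ref{energy} applies. We now sum over frequencies, using Bernstein's
inequality for $\nu<1/T$. The bounds \eqref{Z} give
\[
\int_{I_T}\|\nabla W\|_{W^{N-1,\infty}}dt\ls\ep_0,\qquad
\int_{I_T}\|W\|^2_{W^{N,\infty}}dt\ls\ep_0^2T^{-1+2\kappa},
\]
and together with \eqref{sharp} they give
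\[
\int_{I_T}\cC'dt\ls\ep_0(\log2T)^{3/2}.
\]
Hence $\int_0^t\cC\ls\ep_0\log(2+t)$ and $S\ls\ep_0(1+t)^{C_*\ep_0}$. Using
\eqref{boot} for $R$ inside the integral in Proposition \ref{energy}, we get
\[
R\ls(1+t)^{C_*\ep_0}\Big(\ep_0
+\ep_0\ep_1(1+t)^{\delta(1-1/N)+C_*\ep_0}\log^{5/2}(2+t)\Big)
\ls\ep_0(1+t)^\delta,
\]
provided $\ep_0$ is small.

The left side of \eqref{boot} is therefore $O(\ep_0)$, which improves
\eqref{boot}. The estimates on the data show that \eqref{boot} holds for
$T_*=0$. By continuity and the continuation criterion, the solution is global.
The bounds \eqref{m1} and \eqref{m2} follow from those on $Z$, $S$ and $R$.

\subsection{Scattering and general data}
By Proposition \ref{L2}, the profile $e^{it\Lambda}w_\nu$ converges in $L^2$, with
error $O(\ep_0\jb t^{-s}\nu^{1/4}\jb\nu^{-9N/8})$. By Proposition \ref{corr},
$P_\nu\cB_\nu$ obeys the same bound. Summing over $\nu$ gives \eqref{m3}.

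Finally, radial cutoffs and radial mollifiers approximate any data satisfying
\eqref{data} by Schwartz data, in the norm of \eqref{data}. On bounded time
intervals the corresponding functions $W$ are bounded in $H^{3N/2-1}$ and in
$L^2(|x|^{2s}dx)$, and they are equicontinuous in time. So a subsequence converges
in $C_tH^{N+2}$.

The map $\fF$ depends only on $W$, and does so continuously by Lemma \ref{local}.
Hence $\psi=\psi_0+\int_0^t\fF_2$ converges too, and the limit solves \eqref{ww}.
The bounds \eqref{m1} and \eqref{m2}, and the Cauchy estimate for $e^{it\Lambda}u$
that underlies \eqref{m3}, pass to the limit. Uniqueness follows from \cite{ABZ}.
This proves Theorem \ref{main}. \qed

\end{document}
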